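\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\WF}{\operatorname{WF}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An Analytic Liv\v sic Theorem]
{An Analytic Liv\v sic Theorem for Partially Hyperbolic Diffeomorphisms
with One-Dimensional Center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}
A theorem of de la Llave~\cite{l} says that if $f$ is a real-analytic Anosov
diffeomorphism and $\varphi$ is a real-analytic function, then every
continuous solution of the cohomological equation
\begin{equation}\label{cohom}
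\Phi\circ f-\Phi=\varphi
\end{equation}
is real-analytic. A theorem of Wilkinson~\cite{w} says that solutions are
$C^r$ when $f$ is only partially hyperbolic, provided that $f$ is accessible
and satisfies a bunching condition depending on~$r$. Wilkinson left the
real-analytic case as an open problem \cite[\S12]{w}. We solve it here for
diffeomorphisms with one-dimensional center, and so in particular in
dimension three. No bunching condition is imposed.

Let $M$ be a closed connected real-analytic manifold of dimension~$n$. A
diffeomorphism $f$ of $M$ is {\em partially hyperbolic with one-dimensional
center\/} if there are a continuous invariant splitting
$TM=E^s\oplus E^u\oplus E^c$ into non-zero bundles, with $E^c$ a line bundle,
and a Riemannian metric such that at every point
$$\|Df|_{E^s}\|<\min(1,\gamma),\qquad
\|(Df|_{E^u})^{-1}\|^{-1}>\max(1,\gamma),$$
where $\gamma=\|Df|_{E^c}\|$. The bundles $E^s$ and $E^u$ are tangent to the
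stable and unstable foliations. The {\em accessibility class\/} of a point
consists of the points which can be reached from it by finitely many paths,
each in a leaf of one of these foliations. We call $f$ {\em accessible\/} if
there is only one class.

The principal result is the following.

\begin{theorem}\label{main}
Let $f$ be an accessible real-analytic partially hyperbolic diffeomorphism
with one-dimensional center, and let $\varphi$ be a real-analytic function
on~$M$. Then every continuous solution of \eqref{cohom} is real-analytic.
\end{theorem}

Accessibility is $C^1$-open and $C^r$-dense when the center is
one-dimensional \cite{d,bhhtu}. If $f$ has a periodic orbit with non-zero
center exponent, then the bunching hypothesis of \cite{w} fails for
large~$r$, so that \cite{w} does not even give $\Phi\in C^\infty$. If $f$
preserves volume, then by \cite[Theorem~A, III]{w} a measurable solution
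agrees almost everywhere with a continuous one, so
Theorem~\ref{main} covers measurable solutions too. Two three-dimensional
examples show the part played by accessibility.

\begin{example}\label{product}
Let $f$ be the product of a hyperbolic automorphism of the two-torus with the
identity of the circle. The accessibility classes are tori. Every continuous
function of the circle variable solves \eqref{cohom} with $\varphi=0$, so the
conclusion of Theorem~\ref{main} fails.
\end{example}

\begin{example}\label{heisenberg}
Let $f$ be a partially hyperbolic automorphism of a Heisenberg nilmanifold.
In suitable local coordinates $(s,u,t)$, the stable and unstable leaves are
the integral curves of $\pa_s+u\pa_t$ and $\pa_u-s\pa_t$. Their
complexifications are
$$s\mapsto(s,u,c+su)\quad(u,c\in\R),\qquad
u\mapsto(s,u,c-su)\quad(s,c\in\R).$$
They all lie in the hyperquadric $\{\Im t=\Im(s\overline u)\}$, and they meet
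$\R^3$ in Levi-null directions. This hyperquadric, with edge $\R^3$, is the
model case \cite[Example~1.3]{eg} of the edge-of-the-wedge theorem of
Eastwood and Graham for CR functions.
\end{example}

The equation \eqref{cohom} enters our proof only through one consequence.
Call a continuous function {\em leafwise analytic\/} if its restrictions to
the local stable and unstable manifolds extend holomorphically, with a
uniform bound, to complex neighborhoods of uniform size. For such functions
we have a result which does not presuppose accessibility.

\begin{theorem}\label{leafwise}
Let $f$ be a real-analytic partially hyperbolic diffeomorphism with
one-dimensional center, and let $\Phi$ be leafwise analytic. Then the analytic
singular support of $\Phi$ is a union of accessibility classes, each with
empty interior. In particular, $\Phi$ is real-analytic if $f$ is accessible.
\end{theorem}

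This is an analytic form of Journ\'e's lemma~\cite{j} for two foliations
whose tangent spaces do not span. It also has a consequence for conjugacies.

\begin{theorem}\label{conjugacy}
Let $f$ and $\tilde f$ be real-analytic partially hyperbolic diffeomorphisms
of closed three-manifolds, with $f$ accessible. Then every $C^1$
diffeomorphism conjugating $f$ to $\tilde f$ is real-analytic.
\end{theorem}

Our method comes from \cite{eg}. There, analytic discs are attached to a
`folding screen' (the term is Komatsu's~\cite{k}), the conclusion is shown to
survive some wiggling, and the classical edge-of-the-wedge theorem finishes
the argument. We regard $M$ as an edge in its complexification, and the
complexified stable and unstable leaves as the two panels of a screen. They
wiggle far more than the sets in \cite{eg}, since they vary only H\"older
continuously. After a suitable blow-up, however, they converge uniformly to
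graphs over a flat folding screen, and uniform convergence turns out to be
enough. The discs show that a singularity of $\Phi$ forces the limiting
graphs to fit together into complex hypersurfaces. The blow-up is chosen so
that they do not.

Several other ideas are borrowed. The deformation of Gaussian integrals is
that of Baouendi and Treves~\cite{bt}, and the use of leafwise analytic
Jacobians is de la Llave's~\cite{l}. Lemma~\ref{saturated} is a version for
rough foliations of the propagation theorem of Hanges and Treves~\cite{ht}.
The blow-up is an improvement-of-flatness argument of the kind going back to
De Giorgi. Related dichotomies between flatness and quantitative
non-integrability were proved in dimension three by Tsujii and
Zhang~\cite{tz} and by Eskin, Potrie and Zhang~\cite{epz}. For analytic vector
fields satisfying H\"ormander's condition, as in Example~\ref{heisenberg},
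the passage from separate to joint analyticity is due to Helffer and
Mattera~\cite{hm}. Lefeuvre and Potrie~\cite{lp} have recently studied the
propagation of Sobolev and $C^\infty$ regularity along unstable leaves.

We do not settle Wilkinson's problem for centers of higher dimension. Our
hypothesis is used in Lemma~\ref{parallel}, and in the fact that the
annihilator of $E^s\oplus E^u$ is a line.

In what follows $a$ and $b$ are the ranks of $E^s$ and $E^u$. Coordinates on
$\R^n=\R^a\times\R^b\times\R$ and on its complexification are written
$(s,u,t)$, with $x=(s,u)$ and $w=(u,t)$. Superscripts denote the
corresponding components of a vector. The letter $C$ denotes a positive
constant which may change from line to line.

\section{Folding Screens}\label{screens}
There is no dynamics in this section. We write $\WF(\Phi)$ for the analytic
wave front set. It is invariant under analytic changes of coordinates, and
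it projects onto the analytic singular support
\cite[Theorems 8.5.1 and 8.4.5]{h}. The latter fact is the microlocal form
of the edge-of-the-wedge theorem.

Let $\Phi$ be real and continuous near the closure of a bounded open set
$B\subset\R^n$. Let $Q$ be a positive definite quadratic form on $\R^n$,
extended bilinearly to $\C^n$, and set
$$T(\omega,\lambda)=\int_B\Phi(y)\,e^{-\lambda Q(y-\omega)}\,dy,
\qquad\omega\in\C^n,\ \lambda\geq1.$$
We say that $T$ has {\em exponent\/} at most $m(\omega)$ on a set if
$|T|\leq Ce^{\lambda m(\omega)}$ there, with $C$ independent of $\omega$
and~$\lambda$. We shall use the following criterion
\cite[Theorem~9.6.3]{h}, \cite{sj}.
\begin{itemize}
\item[(W)] If $y\in B$, $0\neq\eta\in\R^n$, and $T$ has exponent at most
$m<Q(\eta)$ on a neighborhood of $y+i\eta$, then the covectors
$\pm Q(\eta,\cdot)$ at $y$ are not in $\WF(\Phi)$.
\end{itemize}

Now let $B=\{|s|<\rho\}\times B'$. By a {\em screen\/} for $\Phi$ on $B$ we
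mean a measurable family of holomorphic graphs $L_c(s)=(s,g_c(s))$ over the
complex ball $|s|<2\rho$, real for real $s$, with the following property.
There are a finite measure $dc$ and uniformly bounded holomorphic functions
$\Phi_c$ on that ball such that
\begin{equation}\label{fubini}
\int\Phi F=\int dc\int_{|s|<\rho}\Phi_c(s)\,F(L_c(s))\,ds
\end{equation}
for all bounded Borel functions $F$ vanishing outside~$B$. We always discard
the graphs whose real parts miss~$B$.

Apply \eqref{fubini} to $T$, and suppose that $v=\Im\omega^s$ satisfies
$|v|<\rho$. If $g_c(s)\in B'$ for all real $|s|\leq\rho$, then by Stokes'
theorem we may deform the ball in the inner integral to the union of the
{\em top\/} and the {\em side}
$$\{s+iv:|s|\leq\rho\},\qquad
\{s+i\vartheta v:|s|=\rho,\ 0\leq\vartheta\leq1\}.$$
Otherwise we leave it undeformed. Thus $T$ has exponent at most the supremum
of
$$-\Re Q(z-\omega)=Q(\Im(z-\omega))-Q(\Re(z-\omega))$$
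over the points $z=L_c(s)$ of the resulting contours. No regularity in $c$
is needed for this.

\begin{lemma}\label{flat}
Let $\rho\leq1$, $\epsilon\leq1/4$, and let $Q$ be the Euclidean form.
Suppose that $\Phi$ has a screen on $B=\{|s|<\rho,\ |w|<6\}$ with
$|g_c(s)-g_c(0)|\leq\epsilon$ for $|s|<2\rho$. Let $|\Re\omega^w|\leq1$ and
$|\Im\omega^w|\leq2$.
\begin{enumerate}
\item For $|\omega^s|\leq\rho/2$, the exponent of $T$ is at most
$(|\Im\omega^w|+\epsilon)^2$.
\item Suppose also that $\Phi$ is holomorphic near the complex set
$\{|s|\leq\delta,\ |w|\leq7\}$, where $0<\delta\leq\rho/2$. For
$|\omega^s|\leq\rho/4$ and $|\Im\omega^w|\geq1/2$, the exponent is at most
$(|\Im\omega^w|+\epsilon)^2-\kappa$, where $\kappa>0$ depends only on $\rho$
and~$\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
An undeformed graph has $|w|\geq11/2$ at its real points and contributes a
negative exponent. On the top and side of a deformed graph the $s$-variables
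contribute at most zero, since $|\Re\omega^s|+|\Im\omega^s|<\rho$. The
$w$-variables contribute at most $(|\Im\omega^w|+\epsilon)^2$. This
proves~(1).

For (2), suppose first that $|\omega^s|\leq\delta/4$. The part of $B$ where
$|s|\geq\delta$ contributes at most $|\Im\omega^w|^2-\delta^2/2$. For each
real $s$ with $|s|<\delta$, translate the ball of integration in $w$ by
$i\Im\omega^w$. Its top contributes at most $\delta^2/16$ and its side a
negative exponent. Hence $T$ has exponent at most
$|\Im\omega^w|^2-\delta^2/2$ for $|\omega^s|\leq\delta/4$. Combine this with
(1) by Hadamard's three circles theorem, applied on complex lines through
$\omega^s=0$. We obtain (2) with
$\kappa=\delta^2\log2/(2\log(2\rho/\delta))$.
\end{proof}

Set $\Delta_r=\{(s,u)\in\C^a\times\C^b:|s|<r,\ |u|<r\}$. The {\em flat
folding screen\/} is $X=X^s\cup X^u$, where
$$X^s=\{(s,u)\in\overline\Delta_2:u\mbox{ is real}\},\qquad
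X^u=\{(s,u)\in\overline\Delta_2:s\mbox{ is real}\}.$$
A pair of {\em heights\/} consists of continuous functions $h^s$ on $X^s$ and
$h^u$ on $X^u$, holomorphic in $s$ and in $u$ respectively, real at real
points, and equal at those real points where $s=0$ or $u=0$. Define $\psi$
on $X$ to be $\Im h^s$ on $X^s$ and $\Im h^u$ on~$X^u$. An {\em attached
disc\/} is a smooth map $A$ of the closed unit disc into $\Delta_{1/4}$,
holomorphic inside, with $A(0)$ real and with boundary in~$X$. Let $m(A)$ be
the mean of $\psi\circ A$ over the unit circle.

\begin{lemma}\label{discs}
There is $\theta\in(0,1/7)$, depending only on $a$ and $b$, with the following
property. If $m(A)=0$ for every attached disc, then $h^s$ and $h^u$ agree on
$X\cap\Delta_{7\theta}$ with a single holomorphic function on
$\Delta_{7\theta}$.
\end{lemma}
\begin{proof}
Choose a non-constant holomorphic function $A_1$ on the unit disc, smooth up
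to the boundary, with $A_1(0)=0$ and with $\Im A_1$ supported in the upper
half of the circle. Then $\Re A_1$ is not constant on the lower half. So we
may choose $A_2$ of the same kind, with $\Im A_2$ supported in the lower
half, for which the mean $I$ of $\Re A_1\Im A_2$ is not zero. Given a real
point $x_0\in\Delta_{1/4}$ and vectors $e\in\R^a$, $e'\in\R^b$, the disc
$$A=x_0+\epsilon(A_1e,A_2e')$$
is attached for small~$\epsilon$.

Suppose for the moment that the heights are smooth. On the upper half of the
circle,
$$\psi\circ A=\epsilon\,\pa_eh^s\Im A_1
+\epsilon^2\big(\tfrac12\pa_e^2h^s\Im(A_1^2)
+\pa_e\pa_{e'}h^s\Re A_2\Im A_1\big)+O(\epsilon^3),$$
with the derivatives taken at~$x_0$. The displayed terms vanish on the lower
half, where there is a similar expansion involving~$h^u$. The imaginary parts
of $A_j$, $A_j^2$ and $A_1A_2$ have mean zero. Therefore
$$m(A)=\epsilon^2I\,\pa_e\pa_{e'}(h^u-h^s)(x_0)+O(\epsilon^3),$$
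and the mixed derivative vanishes.

In general we first mollify in the real variables. This is permissible
because small real translates of attached discs are attached. Thus
$\pa_e\pa_{e'}(h^u-h^s)=0$ in the sense of distributions on the real part of
$\Delta_{1/4}$, and there $h^u-h^s$ is a function of $s$ plus a function
of~$u$. It vanishes where $s=0$ or $u=0$, so it is zero. The heights
therefore define one continuous, separately holomorphic function on
$X\cap\Delta_{1/4}$. By the cross theorem of Bernstein and Siciak
\cite{si,jp}, such a function extends holomorphically to a neighborhood of
the origin which depends only on $a$ and~$b$.
\end{proof}

We now let the screen wiggle.

\begin{lemma}\label{wiggling}
Let $h^s,h^u$ be heights and let $\Phi_k$ be continuous real functions.
Suppose that, for each $R$ and all large $k$, the function $\Phi_k$ has a
screen on $B_R=\{|s|<1,\ |u|<1,\ |t|<R\}$ whose graphs have the form
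\begin{equation}\label{model}
s\longmapsto\big(s,\;u_c+o(1),\;t_c+h^s(s,u_c)+o(1)\big),\qquad|s|<2.
\end{equation}
Here $u_c$ and $t_c$ are real, $|u_c|\leq2$, and for fixed $R$ the errors tend
to zero uniformly as $k\to\infty$. Suppose the same with $s$ and $u$
interchanged. Suppose finally that $\WF(\Phi_k)$ contains a covector
$dt+\xi_k\cdot dx$ at a point $(x_k,t_k)$, where $\xi_k$ and $t_k$ are bounded
and $x_k\to x_0$. Then $m(A)=0$ for every attached disc with $A(0)=x_0$.
\end{lemma}
\begin{proof}
Suppose that $m(A)\neq0$ and let $\sigma=\pm1$ be its sign. For a large
constant $K$, take
$$Q=K\,x\cdot x+t^2/K,\qquad R=K^2,\qquad
\eta_k=\sigma\big(\xi_k/(2K),\,K/2\big).$$
Then $Q(\eta_k,\cdot)=\frac\sigma2(dt+\xi_k\cdot dx)$ and $Q(\eta_k)\geq K/4$.
Below, $C$ is independent of $K$, and $o(1)$ refers to $k\to\infty$ with $K$
fixed.

Let $\zeta\in X^s\cap\Delta_{1/4}$, and consider $\omega$ with
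$$|\omega^x-\zeta|\leq C/K,\qquad|\omega^t-t_k-i\sigma K/2|\leq1/K.$$
For large $K$ we have $|\omega^s|,|\omega^u|\leq1/3$ and
$|\Im\omega^u|\leq C/K$. Use the screen \eqref{model}. On its graphs $\Im t$
is bounded, so the $t$-variable contributes to the exponent at most
$$K/4-\sigma\Im t+C/K-(\Re t-\Re\omega^t)^2/K.$$
On the side of a deformed graph the $s$-variables contribute at most $-K/3$,
so the total is negative. An undeformed graph satisfies either
$|u|\geq1-o(1)$ at all its real points or $|t|\geq K^2-C$ at all of them. In
both cases the total is again negative. On the top of a deformed graph the
total is at most
\begin{multline*}
K/4-K|s-\Re\omega^s|^2-K|u_c-\Re\omega^u|^2\\
-\sigma\Im h^s(s+i\Im\omega^s,u_c)+C/K+o(1),
\end{multline*}
where $s$ is real. Since $h^s$ is uniformly continuous, $T$ has exponent at
most
\begin{equation}\label{onscreen}
K/4-\sigma\psi(\zeta)+\epsilon_K+o(1),
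\end{equation}
where $\epsilon_K\to0$ as $K\to\infty$. The other screen gives the same
bound for $\zeta\in X^u\cap\Delta_{1/4}$.

Now let $\omega$ be within $1/K$ of $(x_k,t_k)+i\eta_k$. The disc
$(\omega^x+A-x_0,\omega^t)$ has center $\omega$, and for large $k$ the bound
\eqref{onscreen} applies at each of its boundary points, with $\zeta$ the
corresponding value of~$A$. As $\log|T|$ is subharmonic on this disc, the
exponent at $\omega$ is at most $K/4-|m(A)|+\epsilon_K+o(1)$. This is less
than $K/4$ if first $K$ and then $k$ is large, which contradicts~(W).
\end{proof}

\section{Plaques}\label{plaques}
From now on $f$ is as in Theorem~\ref{leafwise}. The inequalities defining
partial hyperbolicity are strict, so we may take the metric to be analytic.
The {\em chart at\/} $p$ is the exponential map composed with a linear
isomorphism $\R^n\to T_pM$ taking the three factors isometrically onto $E^s$,
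$E^u$, $E^c$. These charts, their transition maps, and the expressions for
$f^{\pm1}$ extend holomorphically, with uniform bounds, to complex balls of
fixed radius. The invariant bundles are H\"older continuous \cite{psw}. We
let $\alpha\in(0,1)$ be a H\"older exponent, which we are free to decrease.
Each statement about stable leaves has an unstable counterpart, obtained by
replacing $f$ with~$f^{-1}$.

Choose smooth functions $\nu,\mu$ with
$\|Df|_{E^s}\|<\nu<\mu<\min(1,\gamma)$. Write
$\nu_j(p)=\nu(p)\cdots\nu(f^{j-1}p)$, and similarly $\mu_j$ and~$\gamma_j$.
By H\"older continuity these products have {\em bounded distortion}: their
values at two points have bounded ratio if the distance between the $i$th
iterates is $O(\mu_i)$ for $i<j$. Set $\|(s,w)\|=\max(|s|,|w|)$.

\begin{lemma}\label{orbits}
There is $\epsilon_0>0$ with the following property. Let $m$ be $\nu$ or
$\mu$, let $p\in M$ and $k\geq1$, and write $m_j=m_j(p)$. For complex $s,w$
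with $|s|\leq\epsilon_0$ and $|w|\leq\epsilon_0m_k$, there is a unique orbit
$z_0,\dots,z_k$, with $z_j$ in the complexified chart at $f^jp$, such that
$$z_0^s=s,\qquad z_k^w=w,\qquad\|z_j\|\leq\epsilon_0m_j.$$
It is holomorphic in $(s,w)$ and real for real data. Changing the data to
$(s',w')$ changes $z_j$ by at most $m_j\max(|s-s'|,|w-w'|/m_k)$. The same
holds for $k=\infty$, with $w$ omitted.
\end{lemma}
\begin{proof}
In these charts $f$ is $(s,w)\mapsto(A_js,B_jw)+R_j(s,w)$, where $R_j$
vanishes to second order, $\|A_j\|<\nu(f^jp)$, and
$\|B_j^{-1}\|=1/\gamma(f^jp)$. The equations to be solved are
$$z_0^s=s,\quad z_{j+1}^s=A_jz_j^s+R_j^s(z_j),\quad
z_k^w=w,\quad z_j^w=B_j^{-1}\big(z_{j+1}^w-R_j^w(z_j)\big).$$
For small $\epsilon_0$, the right-hand sides define a contraction of the ball
of radius $\epsilon_0$ in the norm $\sup_j\|z_j\|/m_j$. The assertions
follow.
\end{proof}

For $k=\infty$ and $m=\nu$ the points $z_0$ form the complexified local stable
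manifold of~$p$. Fix $\epsilon_1$ much smaller than $\epsilon_0$. In any
chart, the complexified local stable manifold through a real point $q$ with
$\|q\|<\epsilon_1$ is then a holomorphic graph $L(s)=(s,g(s))$ over
$|s|<4\epsilon_1$, of slope at most $1/10$. We call it a {\em stable plaque}.
With $C$ independent of $\epsilon_1$, it satisfies
\begin{gather}
|Dg(s)|\leq C(\|q\|+|s|)^\alpha,\label{slope}\\
\operatorname{dist}(f^jL(s),f^jq)\leq C\epsilon_1\nu_j(q).\label{contract}
\end{gather}
Unstable plaques are likewise graphs over~$u$. Given a leafwise analytic
function, we take $\epsilon_1$ so small that it is holomorphic and uniformly
bounded on all plaques.

\begin{lemma}\label{density}
Let $\Phi$ be leafwise analytic. Label the stable plaques in a chart by
$c=g(0)$. Then \eqref{fubini} holds near the origin, with $dc$ Lebesgue
measure and $\Phi_c=(\Phi\circ L_c)J_c$, where the $J_c$ are holomorphic and
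uniformly bounded.
\end{lemma}
\begin{proof}
The stable foliation is absolutely continuous, and for real $s$ the holonomy
$c\mapsto g_c(s)$ has Jacobian
$$J_c(s)=\prod_{j\geq0}\frac{d_j(f^jL_c(0))}{d_j(f^jL_c(s))}$$
(see \cite{ps}, and \cite{av} for pointwise partial hyperbolicity). Here
$d_j$ is the determinant of the map induced by $Df$ on $TM/E^s$. We compute
it in the $w$-coordinates of the given chart at time $0$, and of the chart
at $f^jL_c(0)$ at each time $j>0$. Since the plaques are holomorphic graphs,
$d_j$ extends holomorphically to the $j$th plaque, where it and its
reciprocal are uniformly bounded. By \eqref{contract} and Cauchy's estimates,
the product converges uniformly for complex~$s$. Now apply Fubini's theorem.
\end{proof}

It follows that the stable plaques form a screen for $\Phi$ in any
holomorphic coordinates, real on $M$, which contain the relevant parts of the
plaques and whose first $a$ components are a multiple of~$s$. The Jacobian of
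the change of coordinates is absorbed into~$\Phi_c$.

Let $L$ be a stable and $L'$ an unstable plaque, both passing near the
origin. The projections of their real parts to $x$-space meet in exactly one
point, the {\em crossing}. The {\em gap\/} $\tau(L,L')$ is the value of $t$ on
$L$ minus its value on $L'$ at the crossing. Its modulus is comparable to the
distance between the real parts. In particular it changes only by a bounded
factor under a change of chart.

\begin{lemma}\label{parallel}
For plaques passing near the origin, and real $|s|\leq2\epsilon_1$, the
following hold.
\begin{enumerate}
\item If stable plaques $L,L_*$ pass through real points at distance $\ell$,
then $|L(s)-L_*(s)|\leq C\ell^\alpha$.
\item Given a stable plaque $L$ and an unstable plaque $L'$, there is a
stable plaque $L_*$ through a real point of $L'$ such that
$|L(s)-L_*(s)|\leq C|\tau(L,L')|$.
\end{enumerate}
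\end{lemma}
\begin{proof}
Let $\Gamma$ be a real curve of small length $\ell$ from $q\in L$ to a point
of~$L_*$. Let $\ell_j$ be the length of $f^j\Gamma$, and take all products
at~$q$. Let $k$ be the first time at which $\ell_k\geq\epsilon_1\nu_k$. By
\eqref{contract} and bounded distortion, $f^j\Gamma$, $f^jL$ and $f^jL_*$ lie
within $C\epsilon_1\nu_j$ of $f^jq$ for $j\leq k$.

Let $\delta_j$ be the difference of $f^jL_*(s)$ and $f^jL(s)$ in the chart at
$f^jq$. Then $|\delta_0^s|\leq|\delta_0^w|$, and $\delta_{j+1}$ is obtained
from $\delta_j$ by a linear map within $C\epsilon_1\nu_j$ of
$A_j\oplus B_j$. Inductively, $|\delta_j^s|\leq|\delta_j^w|$ and
$$|\delta_{j+1}^w|\geq\big(\gamma(f^jq)-C\epsilon_1\nu_j\big)|\delta_j^w|.$$
Hence $|\delta_0|\leq C\epsilon_1\nu_j/\gamma_j$ for $j\leq k$. If $k=\infty$
the plaques coincide. Otherwise
\begin{equation}\label{cone}
|L(s)-L_*(s)|\leq C\epsilon_1\nu_k/\gamma_k\leq C\ell_k/\gamma_k.
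\end{equation}

For (1), let $\Gamma$ be a segment. Since $\ell_j/\nu_j$ grows at most
exponentially, $k\geq C^{-1}\log(1/\ell)-C$. The first bound in \eqref{cone}
gives (1), after decreasing~$\alpha$.

If $\Gamma$ is tangent to $E^c$, then $\ell_k\leq C\gamma_k\ell$ by bounded
distortion, and \eqref{cone} gives the bound~$C\ell$. So for (2) it suffices
to join $L$ to $L'$ by such a curve of length $O(|\tau|)$, where
$\tau=\tau(L,L')$. Near the origin $E^c$ is spanned by a continuous vector
field close to~$\pa_t$. Let $F^\vartheta$ be the flow of a smooth
approximation to it, and let $(s_0,u_0)$ be the crossing. Each of the three
components of $F^\vartheta(L(s))-L'(u)$ differs from that of
$(s-s_0,u_0-u,\vartheta+\tau)$ by at most
$\frac12\max(|s-s_0|,|u-u_0|,|\vartheta|)$. By Brouwer's theorem there is a
zero at which this maximum is at most $2|\tau|$. Letting the approximation
converge, we obtain the required curve from the Arzel\`a--Ascoli theorem.
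\end{proof}

Part (2) is a form of the familiar regularity of stable holonomy in the
center direction \cite{psw}. We have given the proof because we do not assume
that a center foliation exists.

\section{A Normal Form}\label{normalform}
Let $S$ be a non-empty union of accessibility classes. For $p\in S$, work in
the chart at~$p$. For real $u$, let $G^s(\cdot,u)$ be the stable plaque through
the point with coordinate $u$ on the unstable plaque of~$p$. For real $s$,
define the unstable plaque $G^u(s,\cdot)$ in the same way. We measure the
failure of quadrilaterals to close by
$$D(r_1,r_2)=\sup\big\{|\tau(G^s(\cdot,u),G^u(s,\cdot))|:
p\in S,\ |s|\leq r_1,\ |u|\leq r_2\big\}.$$

\begin{lemma}\label{dichotomy}
Either every accessibility class in $S$ has empty interior, or there is $d$
such that $D(r,r)\geq r^d$ for all small~$r$.
\end{lemma}
\begin{proof}
Only real points of plaques occur in this proof. We claim that for small
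$r_1,r_2$ and $0<\sigma\leq r_1$,
\begin{equation}\label{subdivide}
D(r_1,r_2)\leq C\sigma^{-1}D(C\sigma,Cr_2^\alpha)^\alpha,
\end{equation}
provided that the right-hand side is at most $r_2^\alpha$. Divide the stable
side of a quadrilateral by points $p=p_0,\dots,p_J$, with spacing at most
$\sigma$ and $J\leq1/\sigma$. Let $q_0$ be the end of the unstable side, and
write $D'=D(C\sigma,Cr_2^\alpha)$. Suppose that $q_j$ lies on the unstable
plaque of $p_j$, within $Cr_2^\alpha$ of~$p_j$. Since $p_j\in S$, there is a
point $q_{j+1}$ on the unstable plaque of $p_{j+1}$ within $CD'$ of the stable
plaque of~$q_j$. By Lemma~\ref{parallel}(1), the stable plaque of $q_{j+1}$ is
within $C(j+1)(D')^\alpha\leq r_2^\alpha$ of that of $q_0$. The latter is within
$Cr_2^\alpha$ of the stable plaque of~$p$. So $q_{j+1}$ is within
$Cr_2^\alpha$ of $p_{j+1}$, with a constant independent of $j$, and the
induction continues. The point $q_J$ gives \eqref{subdivide}. There is a
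symmetric inequality in which the unstable side is subdivided.

Choose $d$ with $\alpha(\alpha d-1)-1/\alpha\geq1$, and suppose that
$D(r,r)<r^d$ for a sequence $r\to0$. For a fixed small $r_0$,
\eqref{subdivide} gives
$$D\big(r_0,(r/C)^{1/\alpha}\big)\leq Cr^{\alpha d-1}.$$
For a fixed $r_1$ with $Cr_1^\alpha\leq r_0$, the symmetric inequality then
gives
$$D(r_1,r_1)\leq Cr^{-1/\alpha}r^{\alpha(\alpha d-1)}\leq Cr.$$
Hence $D(r_1,r_1)=0$.

The rest is standard (compare \cite{rru}). For $p\in S$ and small $r$, the
points $G^s(s,u)$ with $|s|,|u|<r$ form a topological hypersurface, which we
call a plate. It contains a neighborhood of each of its points $q$ in the
stable leaf of~$q$. The same is true for the unstable leaf. Indeed, since
quadrilaterals close, the nearby plaques $G^s(\cdot,u')$ meet that leaf, at
points depending continuously and injectively on $u'$, and invariance of
domain applies. Thus a small plate at $q$ is an open subset of the plate
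at~$p$. Plates have uniform size, so by induction the points which can be
reached from $p$ by $j$ short paths in leaves lie in finitely many compact
plates. By Baire's theorem the class of $p$ has empty interior.
\end{proof}

In the second case we can blow up to a folding screen whose panels do not fit
together. Let $\theta$ be the constant of Lemma~\ref{discs}.

\begin{lemma}\label{normal}
Suppose that $D(r,r)\geq r^d$ for all small~$r$. Then there are heights
$h^s,h^u$, points $p_k\in S$, positive numbers $r_k,N_k\to0$, and holomorphic
functions $P_k$ on $\Delta_{6r_k}$, real at real points and bounded by $r_k$,
such that in the coordinates
$$\hat x=x/r_k,\qquad\hat t=(t-P_k(x))/N_k$$
on the chart at $p_k$ the following hold.
\begin{enumerate}
\item For each $R$, the stable plaques meeting $B_R$ have the form
\eqref{model}, and the unstable plaques have the corresponding form.
\item For each real $x_0\in\Delta_1$ there are points of $S$ at which
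$\hat x\to x_0$ and $\hat t$ is bounded.
\item No holomorphic function on $\Delta_{7\theta}$ agrees with both $h^s$
and~$h^u$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p\in S$, let $\Sigma_p(r)$ consist of the points $G^s(s,u)$ with $u$ real
and the points $G^u(s,u)$ with $s$ real, where $|s|,|u|\leq4r$. By
\eqref{slope}, each of these points is $(s,u,0)+O(r^{1+\alpha})$. Set
$$N_p(r)=\inf_P\,\sup_{\Sigma_p(r)}|t-P(x)|,\qquad N(r)=\sup_{p\in S}N_p(r),$$
where $P$ runs over the holomorphic functions on $\Delta_{6r}$ which are real
at real points and satisfy $|P|\leq r$. The two points over a crossing have
the same value of $P$, and $P=0$ is allowed. Therefore
\begin{equation}\label{DN}
r^d\leq D(r,r)\leq2N(r)\leq Cr^{1+\alpha}.
\end{equation}

We first choose the scales. The function
$\Omega(r)=\sup_{r'\leq r}N(r')/(r')^{1+\alpha}$ is finite, non-decreasing,
and at least $r^d/2$. So there are $\rho_k\to0$ with
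$\Omega(\rho_k)\leq\theta^{-d-1}\Omega(\theta\rho_k)$. Choose $r_k\leq\rho_k$
and $p_k\in S$ such that
\begin{equation}\label{Nk}
N_k:=N_{p_k}(\theta r_k)\geq
\tfrac12\Omega(\theta\rho_k)(\theta r_k)^{1+\alpha}.
\end{equation}
Then, for large $k$,
\begin{equation}\label{scales}
r_k^{d+3}\leq N_k\leq Cr_k^{1+\alpha},\qquad
N(\delta r_k)\leq C\delta^{1+\alpha}N_k\quad(0<\delta\leq1).
\end{equation}
Choose $P_k$, as in the definition of $N_{p_k}(r_k)$, so that
$|\hat t|\leq C$ on $\Sigma_{p_k}(r_k)$. Write $r=r_k$. The functions
$P_k(rx)/r$ are bounded on $\Delta_6$, and any limit of them vanishes on the
real part of~$\Delta_4$. Hence
\begin{equation}\label{smallP}
P_k=o(r)\quad\mbox{and}\quad\nabla P_k=o(1)\quad\mbox{on }\Delta_{5r}.
\end{equation}
Define
$$h_k^s(s,u)=\hat t(G^s(rs,ru)),\qquad h_k^u(s,u)=\hat t(G^u(rs,ru)).$$
These functions are uniformly bounded for $|s|,|u|\leq4$, and each is
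holomorphic in its complex variable.

Next we show that nearby plaques are almost vertical translates of one
another. Let $L$ be a stable and $L'$ an unstable plaque, each through a real
point with $|s|,|u|\leq3r$ and $t=o(r)$. Put $\tau=\tau(L,L')$ and
$\ell=|\tau|+N_k$, so that $\ell=o(r)$. Let $L_*$ be given by
Lemma~\ref{parallel}(2). By the two-constants theorem,
$$|L(s)-L_*(s)|\leq C\ell^{1-C|\Im s|},\qquad|s|\leq\epsilon_1.$$
Since $\ell\geq r^{d+3}$, this is $O(\ell)$ for $|s|\leq r^{1/2}$. By
Cauchy's estimates, $L-L_*$ varies by only $o(\ell)$ on $|s|\leq4r$. The
plaques $L_*$ and $L'$ have slope $o(1)$ there, and they meet within
$O(\ell)$ of the crossing of $L$ and~$L'$. So at that crossing the
$t$-component of $L-L_*$ is $\tau+o(\ell)$. With \eqref{smallP} we obtain
\begin{equation}\label{translate}
\hat t(L(s))-\hat t(L_*(s))=\big(\tau+o(\ell)\big)/N_k,\qquad|s|\leq4r.
\end{equation}

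Apply this with $L'$ the unstable plaque of $p_k$, and with $L$ passing
through a real point $q$ at which $|\hat s|,|\hat u|\leq3$ and
$|\hat t|\leq R$. Then $L_*=G^s(\cdot,ru_L)$ with $u_L=\hat u(q)+o(1)$.
Evaluating \eqref{translate} at $q$ shows that $\tau=O(N_k)$. Thus in the new
coordinates $L$ is
\begin{equation}\label{almost}
s\longmapsto\big(s,\;u_L+o(1),\;\tau/N_k+h_k^s(s,u_L)+o(1)\big),
\qquad|s|\leq4,
\end{equation}
uniformly for fixed~$R$. Unstable plaques are similar. In particular, by
Cauchy's estimates, $\hat t$ is uniformly Lipschitz along all these plaques
over the ball of radius~$3$.

To pass to a limit we need equicontinuity of $h_k^s$ in~$u$. Fix a small
$\delta$. We claim that for real $s,u,\tilde u$ of modulus at most $2$, with
$|u-\tilde u|\leq\delta$,
\begin{equation}\label{equi}
|h_k^s(s,\tilde u)-h_k^s(s,u)|\leq C\delta^\alpha+o(1)
\end{equation}
uniformly as $k\to\infty$. Let $L=G^s(\cdot,ru)$ and
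$\tilde L=G^s(\cdot,r\tilde u)$. Let $L'_s$ be the unstable plaque through the
point of $L$ with $\hat s=s$, and set $\chi(s)=\tau(\tilde L,L'_s)/N_k$. By the
Lipschitz bound,
$$\chi(s)=h_k^s(s,\tilde u)-h_k^s(s,u)+O(\delta)+o(1).$$
In particular $\chi$ is bounded. It vanishes at the value $s_0=o(1)$ for which
$L'_{s_0}$ is the unstable plaque of~$p_k$. Let $|s'-s|\leq\delta$, and apply
\eqref{translate} to $\tilde L$ and~$L'_s$. We get a stable plaque $L_*$,
meeting $L'_s$, which up to $o(1)$ is $\tilde L$ lowered by $\chi(s)$.
Therefore
$$\tau(L_*,L'_{s'})/N_k=\chi(s')-\chi(s)+o(1).$$
The plaques $L,L'_s,L_*,L'_{s'}$ form a quadrilateral with its corner
$L\cap L'_s$ in $S$ and with sides $O(\delta r)$. By \eqref{DN} and
\eqref{scales},
$$|\chi(s')-\chi(s)|\leq CD(C\delta r,C\delta r)/N_k+o(1)
\leq C\delta^{1+\alpha}+o(1).$$
Going from $s_0$ to $s$ in $O(1/\delta)$ steps proves \eqref{equi}.

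By \eqref{equi} and the Arzel\`a--Ascoli argument, a subsequence of $h_k^s$
converges uniformly on the real part of $\overline\Delta_2$ to a continuous
limit. By the two-constants theorem it converges uniformly on $X^s$, say
to~$h^s$. In the same way we may suppose that $h_k^u\to h^u$ on~$X^u$. For
real $s$, both $h_k^s(s,0)$ and $h_k^u(s,0)$ are, up to $o(1)$, the value of
$\hat t$ at the point with $\hat s=s$ on the stable plaque of~$p_k$. So
$h^s(s,0)=h^u(s,0)$, and similarly $h^s(0,u)=h^u(0,u)$. Thus $h^s,h^u$ are
heights. Now (1) follows from \eqref{almost}, and the points $G^s(rx_0)$
give~(2).

Finally, suppose that a holomorphic function $h$ on $\Delta_{7\theta}$ agrees
with both heights. By \eqref{smallP} and \eqref{scales}, the function
$P_k(x)+N_kh(x/r)$ is allowed in the definition of $N_{p_k}(\theta r)$ for
large~$k$. It differs from $t$ by $o(N_k)$ on $\Sigma_{p_k}(\theta r)$. This
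contradicts the definition \eqref{Nk} of $N_k$ and proves~(3).
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{leafwise}}
Let $\Phi$ be leafwise analytic. Its real and imaginary parts are leafwise
analytic too, so we may suppose that $\Phi$ is real. Let $S$ be its analytic
singular support. We begin by locating the wave front set.

\begin{lemma}\label{characteristic}
Every covector in $\WF(\Phi)$ annihilates $E^s\oplus E^u$.
\end{lemma}
\begin{proof}
Dilate the chart at $p$ by $1/r$. By Lemma~\ref{density} and \eqref{slope},
the stable plaques form a screen as in Lemma~\ref{flat}, with $\rho=1$ and
$\epsilon=O(r^\alpha)$. Let $|\eta|=1/4$ and $\eta^s\neq0$. If $r$ is small,
then $(|\eta^w|+\epsilon)^2<|\eta|^2$. By Lemma~\ref{flat}(1) and (W), the
covector $\eta$ at $p$ is not in $\WF(\Phi)$. Thus $\WF(\Phi)$ annihilates
$E^s$, and by symmetry it annihilates~$E^u$.
\end{proof}

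\begin{lemma}\label{saturated}
The set $S$ is a union of accessibility classes.
\end{lemma}
\begin{proof}
Let $\rho=\epsilon_1/2$ and suppose that $\Phi$ is analytic near~$p$. By
symmetry, it suffices to show that $\Phi$ is analytic near each real point
$y$ of the stable plaque $L$ of $p$ with $|y^s|\leq\rho/8$.

Take products at $p$ and put $\kappa_k=(\nu_k\mu_k)^{1/2}$, so that
$\nu_k/\kappa_k\to0$ and $\kappa_k/\mu_k\to0$. For large $k$ and complex
$|s|<\epsilon_0$, $|\hat w|<8$, let $Z_k(s,\hat w)$ be the point $z_0$ given by
Lemma~\ref{orbits} with $m=\mu$ and $w=\kappa_k\hat w$. The map $Z_k$ has
holomorphic inverse $z\mapsto(z^s,(f^kz)^w/\kappa_k)$, so $(s,\hat w)$ are
coordinates on a thin tube about~$L$. Comparing with the orbit of $L(s)$, we
see from Lemma~\ref{orbits} that
\begin{equation}\label{tube}
\|f^jZ_k(s,\hat w)-f^jL(s)\|\leq C\mu_j\kappa_k/\mu_k,\qquad j\leq k.
\end{equation}
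In particular $Z_k(s,\hat w)\to L(s)$ uniformly. So there is
$\delta\in(0,\rho/2]$ such that, for all large $k$, the function
$\Phi\circ Z_k$ is holomorphic near $\{|s|\leq\delta,\ |\hat w|\leq7\}$.

Consider the stable plaque through a real point $q=Z_k(s,\hat w)$ with
$|s|<\rho$ and $|\hat w|<6$. By \eqref{tube}, \eqref{contract} and bounded
distortion, each of its complex points $z$ satisfies
$$\|f^jz\|\leq C\epsilon_1\mu_j\leq\epsilon_0\mu_j\quad(j\leq k),\qquad
\|f^kz-f^kq\|\leq C\nu_k.$$
By the uniqueness in Lemma~\ref{orbits} the plaque lies in the tube, and
$\hat w$ varies along it by $O(\nu_k/\kappa_k)$. Hence Lemma~\ref{flat}(2)
applies in the coordinates $(s,\hat w)$, with $\epsilon\to0$ as $k\to\infty$
and with $\kappa>0$ independent of~$k$.

In these coordinates $\hat w(y)\to0$, and the slope of $L$ at $y$ tends to
zero. By Lemma~\ref{characteristic}, any covector of $\WF(\Phi)$ at $y$ is a
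multiple of some $\eta$ with $|\eta^w|=1$ and $|\eta^s|=o(1)$. For large $k$
we have $(1+\epsilon)^2-\kappa<1\leq|\eta|^2$, so (W) excludes this covector.
Therefore $y\notin S$.
\end{proof}

We can now prove Theorem~\ref{leafwise}. Suppose that some accessibility class
in $S$ has interior points. By Lemmas~\ref{saturated} and~\ref{dichotomy}, we
may apply Lemma~\ref{normal} to~$S$. Let $\Phi_k$ denote $\Phi$ in the $k$th
system of coordinates. By Lemma~\ref{density} and Lemma~\ref{normal}(1), it
has the two screens required in Lemma~\ref{wiggling}.

Let $x_0\in\Delta_{1/4}$ be real, and take the points of $S$ given by
Lemma~\ref{normal}(2). By \eqref{model} and Cauchy's estimates, the stable and
unstable tangent spaces at these points have bounded slopes, and their
projections to $\hat x$-space tend to the two coordinate subspaces. The
annihilator of $E^s\oplus E^u$ is therefore spanned by
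$d\hat t+\xi_k\cdot d\hat x$, with $\xi_k$ bounded. At these points
$\WF(\Phi_k)$ is non-empty, and it is symmetric because $\Phi$ is real. So by
Lemma~\ref{characteristic} it contains this covector.
Lemma~\ref{wiggling} now shows that $m(A)=0$ for every attached disc. By
Lemma~\ref{discs}, the heights agree with a single holomorphic function on
$\Delta_{7\theta}$. This contradicts Lemma~\ref{normal}(3), and
Theorem~\ref{leafwise} is proved.

To deduce Theorem~\ref{main}, let $\Phi$ be a continuous solution of
\eqref{cohom}. For a real point $y$ on the stable plaque of $q$, iterating the
equation and using the uniform continuity of $\Phi$ gives
$$\Phi(y)-\Phi(q)=\sum_{j\geq0}\big(\varphi(f^jq)-\varphi(f^jy)\big).$$
The function $\varphi$ is holomorphic on a complex neighborhood of~$M$. For
small $\epsilon_1$, \eqref{contract} therefore shows that the series converges
on the whole complex plaque, with a uniform bound. On unstable plaques we use
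instead
$$\Phi(y)-\Phi(q)=\sum_{j\geq1}\big(\varphi(f^{-j}y)-\varphi(f^{-j}q)\big).$$
So $\Phi$ is leafwise analytic, and Theorem~\ref{leafwise} applies.

\section{Proof of Theorem~\ref{conjugacy}}
Let $\Psi$ be a $C^1$ diffeomorphism with $\Psi\circ f=\tilde f\circ\Psi$. A
dominated splitting into three lines is unique, so $\Psi$ takes the stable
and unstable foliations of $f$ to those of~$\tilde f$. We use the standard
affine structures on these one-dimensional leaves.

Put $\beta=\|Df|_{E^s}\|$, and for $y$ on the stable plaque of $q$ set
$$\varrho_q(y)=\prod_{j\geq0}\frac{\beta(f^jy)}{\beta(f^jq)}.$$
Define $\tilde\beta$ and $\tilde\varrho$ in the same way for~$\tilde f$. The
metrics are analytic, so $\beta$ and the element of arc length extend
holomorphically to the plaques. By \eqref{contract}, so does $\varrho_q$, with
uniform bounds on it and on its reciprocal. Integrating $\varrho_q$ with
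respect to arc length from $q$ therefore gives a holomorphic coordinate on
the plaque. This coordinate and its inverse are bounded on discs of uniform
size.

The function $J=\|D\Psi|_{E^s}\|$ is continuous and positive, and the chain
rule gives $(J\circ f)\,\beta=(\tilde\beta\circ\Psi)\,J$. Iterating this at $y$
and at $q$, and using $J(f^jy)/J(f^jq)\to1$, we find that
$$\tilde\varrho_{\Psi q}(\Psi y)\,J(y)=J(q)\,\varrho_q(y).$$
Thus, in the coordinates just constructed, the restriction of $\Psi$ to the
plaque is linear, with the bounded slope $\pm J(q)$. The same argument applies
to unstable plaques.

By the Morrey--Grauert theorem we may embed the target manifold analytically
in a Euclidean space. The components of $\Psi$ are then leafwise analytic, and
so they are real-analytic by Theorem~\ref{leafwise}.

\end{document}
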